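\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{adefinition}[theorem]{Definition}
\newenvironment{definition}{\begin{adefinition}\rm}{\end{adefinition}}
\newtheorem{aremark}[theorem]{Remark}
\newenvironment{remark}{\begin{aremark}\rm}{\end{aremark}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Absence of Outliers for random matrices with log-concave distribution}
\author{Claude}
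\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study families of $n\times n$ random matrices whose entries have a jointly log-concave law with covariance of order $1/n$. No independence is assumed. We prove that if the law is invariant under simultaneous orthogonal or unitary conjugation, then no self-adjoint polynomial in these matrices has outliers: with high probability, each eigenvalue has at least $ne^{-C/\eps^2}$ eigenvalues within distance $\eps$. Hence convergence of moments implies strong convergence. In particular, every multi-matrix model with a uniformly convex polynomial potential converges strongly, whatever the strength of the interaction. Without any invariance, we obtain bounds of optimal order for the norm of a log-concave matrix and for the deviation of the sum of rank one matrices generated by its columns.
\end{abstract}

\section{Introduction: Problem and Main Results}

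Let $Y$ be a real $n\times m$ random matrix with columns $Y_1,\dots,Y_m$, let $\tau_1,\dots,\tau_m$ be real numbers, and let $H_n^{(0)}$ be a non-random real symmetric matrix. Put
\begin{equation}\label{Hnm}
M_{n,m}=\sum_{\alpha=1}^m\tau_\alpha\,Y_\alpha\otimes Y_\alpha,\qquad H_{n,m}=H_n^{(0)}+M_{n,m}.
\end{equation}
To any hermitian random matrix $H$ with eigenvalues $\lambda_1,\dots,\lambda_n$ we attach its counting measure and the mean of that measure,
\begin{equation}
N_H=\frac1n\sum_{a=1}^n\delta_{\lambda_a},\qquad \overline N_H=\E N_H .
\end{equation}

Marchenko and Pastur \cite{MP} found the limit of $N_{H_{n,m}}$, as $m/n\to c$, for independent columns uniformly distributed on the sphere. Pajor and Pastur \cite{PP} showed that the limit is the same for i.i.d.\ log-concave columns that are isotropic, i.e., centered with covariance $n^{-1}I$. Such a limit ignores any $o(n)$ eigenvalues, and much of the later work concerns the extreme ones. For $H_n^{(0)}=0$ and $\tau_\alpha=1$, their order was found in \cite{ALPT,ALPT2}, their limits in \cite{CT}, their rigidity in \cite{BX}, and their Tracy--Widom fluctuations in \cite{BX,CL}.

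All these results use the independence of the columns. In convex geometry it is just as natural to take a random point of a convex body of matrices, or any log-concave law on the space of matrices. The limiting measure then depends on the law: the unit ball of the operator norm, for instance, leads to a Jacobi ensemble. Two questions nevertheless keep their meaning.
\begin{itemize}
\item[(a)] Is the spectrum no larger, up to a constant, than in the Gaussian case?
\item[(b)] Does the spectrum converge to the support of the limiting measure?
\end{itemize}
The answer to (a) was known for independent columns \cite{ALPT} and for unconditional laws \cite{ALLPT}. General methods, such as the matrix Poincar\'e inequalities of \cite{ABY,HT}, lose a logarithmic factor.

When (b) is asked for all polynomials in several matrices at once, it becomes the problem of \emph{strong convergence}. Haagerup and Thorbj\o rnsen \cite{HaTh} solved it for the GUE, Schultz \cite{Sch} for the GOE, and Collins and Male \cite{CM} for independent invariant matrices. Other approaches are given in \cite{BBH,CGTH}. These works rely on Gaussian or Haar structure. The closest work on interacting matrices that we know is that of Guionnet and Shlyakhtenko \cite{GS}. It uses a diffusion that contracts in operator norm, and so requires the potential to be convex in an operator sense, which is more than log-concavity of the law. For a class of potentials convex in the ordinary sense, convergence of moments was proved by Jekel \cite{Jek}.

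We answer (a) for all log-concave laws, and (b), in its strong form, for all invariant ones. The precise setting is as follows.

\begin{definition}[Log-concave matrices]
A random vector $X$ is log-concave if its law has a log-concave density on some affine subspace, possibly a point. We write $\Cov X\le a$ if $\Var (X,\theta)\le a|\theta|^2$ for all $\theta$. A matrix, or a family of matrices, is regarded as the vector of all its entries.
\end{definition}

\begin{definition}[Invariant families]\label{d:fam}
Let $K>0$ and $0<\kappa\le1$. A family $X=(X_1,\dots,X_d)$ of real $n\times n$ random matrices is a $(K,\kappa)$-\emph{family} if
\begin{itemize}
\item[(i)] $X$ is log-concave, $\Cov X\le K^2/n$, and $\|\E X_j\|\le K$ for all $j$;
\item[(ii)] for some decomposition $n=n_1+\dots+n_q$ with all $n_i\ge\kappa n$, the family $UXU^T=(UX_jU^T)_{j=1}^d$ has the same law as $X$ for every block diagonal $U\in O(n_1)\times\dots\times O(n_q)$.
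\end{itemize}
A polynomial in $X$ is a non-commutative polynomial in the $X_j$ and $X_j^T$ with complex coefficients.
\end{definition}

\begin{remark}
The basic case is $q=1$. Blocks allow rectangular matrices to be included. Unitarily invariant families of complex matrices are covered by passing to real and imaginary parts. Examples are the uniform measures on conjugation-invariant convex bodies of $d$-tuples, normalized as in (i), and the models (\ref{V}) below.
\end{remark}

Our main result, Theorem \ref{t:main}, states that if $P$ is a self-adjoint polynomial in a $(K,\kappa)$-family and $H=P(X)$, then with high probability
\begin{equation}\label{main}
N_H([\lambda-\eps,\lambda+\eps])\ge e^{-C/\eps^2}\quad\text{for every eigenvalue $\lambda$ of $H$}.
\end{equation}
The constant $C$ depends only on $P,K,\kappa$. Thus, whenever the mixed moments of $X$ converge, the norm of every polynomial converges to its norm in the limit. Nothing needs to be known about that limit, nor about the rate of convergence. In Theorem \ref{t:V} we deduce strong convergence for hermitian matrices with density proportional to
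\begin{equation}\label{V}
\exp\{-n\Tr V(X_1,\dots,X_d)\},
\end{equation}
for every polynomial $V$ whose trace is uniformly convex. An example is $V=X_1^2+X_2^2+t(X_1^2+X_2^2)^2$ with any $t>0$. Quadratic $V$ gives a short new proof of the theorem of \cite{HaTh}.

The answer to (a) is Theorem \ref{t:norm}, which needs neither independence nor symmetry: if $Y$ is centered and log-concave with $\Cov Y\le K^2/n$, then $\E\|Y\|\le CK(1+\sqrt{m/n})$. If in addition the columns are isotropic, then
\begin{equation}\label{cov}
\E\Big\|\frac nm\sum_{\alpha=1}^mY_\alpha\otimes Y_\alpha-I\Big\|\le CK^2\Big(\sqrt{\frac nm}+\frac nm\Big).
\end{equation}
This is the optimal rate, obtained for independent columns in \cite{ALPT2}.

Neither log-concavity nor invariance can simply be dropped from (\ref{main}). Add $10\,u\otimes u$ to a GOE matrix with spectrum close to $[-2,2]$; this creates an outlier. If $u$ is a fixed unit vector, the law is log-concave. If $u$ is uniform on the sphere, the law is invariant, and even satisfies a logarithmic Sobolev inequality with constant $O(1/n)$. We do not determine here which non-invariant log-concave laws have outliers.

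The idea of the proof of (\ref{main}) is to observe $X$ through a strong Gaussian noise. The eigenvector of an outlier is a stable function of $X$. By a theorem of Klartag and Putterman \cite{KP}, under a log-concave law a stable function can still be partly predicted at every fixed noise level. Invariance, on the other hand, makes it impossible to predict any single direction once the noise is strong enough. The scheme of combining log-convexity in the noise level with a bound at strong noise goes back to Chatterjee's proof of chaos in Gaussian spin glasses \cite{Cha}.

Section 2 collects the facts on matrix functions and log-concave measures that we use. Section 3 contains the statements and proofs of the theorems.

\section{Necessary Analytic and Probabilistic Facts}

We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for the Euclidean (Hilbert--Schmidt) norm, and $\tr=n^{-1}\Tr$. For a map $\Phi$ between Euclidean spaces, $|\nabla\Phi|^2=\sum_i|\partial_i\Phi|^2$. The letters $C,c$ denote positive constants that never depend on $n$. For $f\in C^1(\mathbb R)$ we put $f[x,y]=(f(x)-f(y))/(x-y)$ and $f[x,x]=f'(x)$.

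\begin{lemma}\label{l:der}
Let $f\in C^1(\mathbb R)$ be real, and let $H$ be a smooth map from a Euclidean space to hermitian matrices. At any point where the differential of $H$ has norm at most $L$,
\[
|\nabla f(H)|^2\le L^2\sum_{a,b=1}^nf[\lambda_a,\lambda_b]^2,
\]
where $\lambda_a$ are the eigenvalues of $H$ at that point.
\end{lemma}

Indeed, in an eigenbasis the differential of $H\mapsto f(H)$ multiplies the $(a,b)$ entry by $f[\lambda_a,\lambda_b]$. The double sum is therefore its squared Hilbert--Schmidt norm.

The Poincar\'e constant $\Lambda(X)$ of a random vector $X$ is the least $\Lambda$ such that $\Var F(X)\le\Lambda\,\E|\nabla F(X)|^2$ for all locally Lipschitz $F$. Summing over coordinates extends this inequality to vector-valued $F$. The next facts are standard (see \cite[Chapter 4]{BGL}).

\begin{lemma}\label{l:poi}
\begin{itemize}
\item[(i)] If $F$ is an $L$-Lipschitz map, then $\Lambda(F(X))\le L^2\Lambda(X)$. If $X,X'$ are independent, then $\Lambda((X,X'))=\max\{\Lambda(X),\Lambda(X')\}$.
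\item[(ii)] If $F$ is real and $L$-Lipschitz, then, with universal constants,
\[
\PP\{|F(X)-\E F(X)|>tL\sqrt{\Lambda(X)}\}\le Ce^{-ct},\qquad t\ge0.
\]
Hence $\|F(X)-\E F(X)\|_{L^p}\le CpL\sqrt{\Lambda(X)}$ for $p\ge1$.
\item[(iii)] (Brascamp--Lieb) If the law of $X$ is a log-concave measure multiplied by $e^{-|x|^2/2\sigma}$, then $\Lambda(X)\le\sigma$.
\item[(iv)] (Bakry--\'Emery) If $X$ has density $e^W$ on a compact connected Riemannian manifold and $\mathrm{Ric}-\nabla^2W\ge\rho>0$, then $\Lambda(X)\le1/\rho$.
\end{itemize}
\end{lemma}

We also use two results on log-concave measures. The first is the recently proved Kannan--Lov\'asz--Simonovits conjecture \cite{BKL} (see also \cite{BK}). It is stated there for isotropic laws, and the form below follows by a linear map.

\begin{theorem}\label{t:KLS}
There is a universal constant $C$ such that $\Lambda(X)\le Ca$ for every log-concave $X$ with $\Cov X\le a$.
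\end{theorem}

For the models (\ref{V}), Lemma \ref{l:poi}(iii) can replace this theorem throughout. The second result is due to Klartag and Putterman \cite{KP}. We include the argument in the form needed here.

\begin{lemma}\label{l:KP}
Let $X$ be a bounded log-concave vector, $g$ an independent standard Gaussian vector, and $\Phi$ a smooth vector-valued function with $\E|\Phi(X)|^2>0$. For $\sigma\ge0$ put
\[
a(\sigma)=\E\,\big|\E\{\Phi(X)\mid X+\sqrt\sigma g\}\big|^2 .
\]
Then
\begin{equation}\label{KP}
a(\sigma)\ge a(0)\exp\Big\{-\sigma\,\frac{\E|\nabla\Phi(X)|^2}{a(0)}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $X$ and $\gamma_\sigma$ the density of $\sqrt\sigma g$. For $\sigma>0$ put
\[
\rho=e^{-\psi}=\mu*\gamma_\sigma,\qquad u=\big((\Phi\mu)*\gamma_\sigma\big)/\rho,
\]
so that $a(\sigma)=\int|u|^2\rho$. The function $\psi$ is convex by Pr\'ekopa's theorem. Since $\mu$ has compact support, $u$, its spatial derivatives and $\nabla^2\psi$ are bounded, and $\rho$ has Gaussian decay, locally uniformly in $\sigma>0$. This justifies the integrations by parts below.

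Both $\rho$ and $u\rho$ solve the heat equation, so $\partial_\sigma u=\frac12\Delta u-(\nabla\psi,\nabla u)$. Let $\mathcal L=\Delta-(\nabla\psi,\nabla)$. Differentiating, and summing over the components of $u$, we find
\begin{align*}
a'&=-\int|\nabla u|^2\rho=\int(u,\mathcal Lu)\rho,\\
a''&=\int\big(|\nabla^2u|^2+2(\nabla^2\psi\,\nabla u,\nabla u)\big)\rho .
\end{align*}
By Bochner's identity, the last integral with $1$ in place of $2$ equals $\int|\mathcal Lu|^2\rho$. Hence $a''\ge\int|\mathcal Lu|^2\rho$, and the Schwarz inequality gives $(a')^2\le aa''$. So $\log a$ is convex on $(0,\infty)$.

Finally, Lemma \ref{l:poi}(iii) applies to the conditional law of $X$ given $X+\sqrt\sigma g$. It yields
\[
0\le a(0)-a(\sigma)\le\sigma\,\E|\nabla\Phi(X)|^2 .
\]
Thus $\log a$ is continuous at $0$, with right derivative at least $-\E|\nabla\Phi|^2/a(0)$. Convexity gives (\ref{KP}).
\end{proof}

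The last lemma will express that a weak observation of a random rotation favors no direction. Curvature bounds of this kind are a known tool for weakly tilted Haar measures (see e.g.\ \cite{GN}).

\begin{lemma}\label{l:group}
Let $n=n_1+\dots+n_q$, where all $n_i$ are even and $n_i\ge\max\{4,\kappa n\}$. Let $\mathcal S=SO(n_1)\times\dots\times SO(n_q)$, and let $A_j,B_j$ be real $n\times n$ matrices with $\sum_j\|A_j\|\,\|B_j\|\le\kappa/64$. Denote by $\nu$ the probability measure on $\mathcal S$ whose density with respect to the Haar measure is proportional to $e^W$, where
\[
W(U)=n\sum_j\Tr (B_j^TUA_jU^T).
\]
Then for every positive semidefinite hermitian matrix $\Phi$,
\begin{equation}\label{post}
\Big\|\int U\Phi U^T\,\nu(dU)\Big\|\le\frac{16}\kappa\,\tr\Phi .
\end{equation}
\end{lemma}

\begin{proof}
In the Hilbert--Schmidt metric, $SO(k)$ has Ricci curvature $(k-2)/4$ (see \cite[Appendix F]{AGZ}). So $\mathrm{Ric}\ge\kappa n/8$ on $\mathcal S$. The geodesics are the curves $e^{tS}U$ with $S$ antisymmetric and block diagonal. The second derivative of $W$ along such a curve at $t=0$ is
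\[
n\sum_j\Tr\big(B_j^T[S,[S,UA_jU^T]]\big)\le4n|S|^2\sum_j\|A_j\|\,\|B_j\|\le\frac{\kappa n}{16}|S|^2 .
\]
By Lemma \ref{l:poi}(iv), the Poincar\'e constant of $\nu$ is at most $16/\kappa n$.

Since the $n_i$ are even, $-I\in\mathcal S$. Also $W(-U)=W(U)$. So for unit vectors $e,w\in\mathbb C^n$ the function $U\mapsto(Ue,w)$ has mean zero under $\nu$. Its gradient has norm at most $1$, and therefore
\[
\int|(Ue,w)|^2\,\nu(dU)\le\frac{16}{\kappa n}.
\]
Let $e$ run over an orthonormal eigenbasis of $\Phi$, multiply by the eigenvalues, and sum. This gives (\ref{post}).
\end{proof}

\section{Proofs of the Main Results}

We begin with three propositions. The first uses only the Poincar\'e inequality. It is a finite-dimensional counterpart of the fact that a free Poincar\'e inequality forces bounded support (see \cite{Bia,LP}).

\begin{proposition}\label{p:norm}
There is a universal constant $C$ such that every real symmetric $n\times n$ random matrix $H$ with $\Lambda(H)<\infty$ satisfies
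\begin{equation}\label{pnorm}
\E\|H-\E H\|\le C\sqrt{n\Lambda(H)} .
\end{equation}
\end{proposition}

\begin{proof}
If $H'$ is an independent copy of $H$, then $\E\|H-\E H\|\le\E\|H-H'\|$ and $\Lambda(H-H')\le2\Lambda(H)$. After rescaling, we may thus assume that $H$ and $-H$ have the same law and that $\Lambda(H)\le1/n$. We must then show that $\E\|H\|\le C$.

Let $m_p=\E\,\tr H^{2p}$ for integer $p\ge0$. For $p\ge1$ the function $f(x)=x|x|^{p-1}$ is odd, so $\E f(H)=0$. The Poincar\'e inequality and Lemma \ref{l:der} give
\[
m_p\le n^{-2}\,\E\sum_{a,b}f[\lambda_a,\lambda_b]^2 .
\]
We have $|f[x,y]|\le\sum_{i+j=p-1}|x|^i|y|^j$. Put $w_{ij}=(1+\min\{i,j\})^2$. Since $\sum_{i+j=p-1}w_{ij}^{-1}\le4$, the Schwarz inequality yields
\begin{equation}\label{rec}
m_p\le4\sum_{i+j=p-1}w_{ij}\,\E\{\tr H^{2i}\,\tr H^{2j}\}.
\end{equation}

We show by induction that $m_p\le b_p:=b^p(p+1)^{-4}$ for $p\le1+\log n$, with a universal $b\ge16$. Note that all $b_p\ge1$ and that $m_0=b_0$. For $1\le i<p$, the function $\xi_i=(\tr H^{2i})^{1/2i}$ is $1$-Lipschitz, and $\E\xi_i\le b_i^{1/2i}$ by the induction hypothesis. By Lemma \ref{l:poi}(ii),
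\[
\|\xi_i\|_{L^{2p}}\le b_i^{1/2i}(1+Cp/\sqrt n).
\]
H\"older's inequality then gives, for $i+j=p-1$,
\[
\E\{\tr H^{2i}\,\tr H^{2j}\}\le b_ib_j\,e^{2Cp^2/\sqrt n}\le C_0b_ib_j ,
\]
where $C_0\ge1$ is universal because $p\le1+\log n$. As $1+\max\{i,j\}\ge(p+1)/2$, it follows from (\ref{rec}) that
\[
m_p\le4C_0b^{p-1}\frac{16}{(p+1)^4}\sum_{i+j=p-1}w_{ij}^{-1}\le\frac{256\,C_0\,b^{p-1}}{(p+1)^4}.
\]
The choice $b=256C_0$ closes the induction. For $p=\lfloor1+\log n\rfloor$ we obtain $\E\|H\|\le(nm_p)^{1/2p}\le\sqrt{eb}$.
\end{proof}

In the next two propositions $X$ is a $(K,\kappa)$-family whose block sizes $n_i$ are even and at least $4$, and which takes values in the convex set
\begin{equation}\label{ball}
\mathcal B_R=\{X:\ \max_j\|X_j\|\le R\}.
\end{equation}

\begin{proposition}\label{p:rev}
There is $s=s(d,R,\kappa)>0$ with the following property. Let $\Phi\neq0$ be a smooth function of $X$ whose values are positive definite hermitian matrices, such that $\Phi(UXU^T)=U\Phi(X)U^T$ for $U\in\mathcal S$. Then
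\begin{equation}\label{rev}
\exp\Big\{-s\,\frac{n^{-2}\E|\nabla\Phi|^2}{\E\,\tr\Phi^2}\Big\}\le\frac{16}{\kappa}\,\frac{\E(\tr\Phi)^2}{\E\,\tr\Phi^2}+de^{-n/2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $s$ so large that $dR(R+3\sqrt s)/s\le\kappa/64$. Let $X^0$ be a copy of $X$, let $U$ be Haar distributed on $\mathcal S$, and let $G_1,\dots,G_d$ be matrices with i.i.d.\ $\mathcal N(0,1/n)$ entries, all independent. By invariance we may take $X=UX^0U^T$. Put
\[
Z=X+\sqrt s\,G,\qquad \Psi=\E\{\Phi(X)\mid X^0,Z\}=\E\{U\Phi(X^0)U^T\mid X^0,Z\}.
\]
By Jensen's inequality and Lemma \ref{l:KP} with $\sigma=s/n$, the left side of (\ref{rev}) is at most $\E|\Psi|^2/\E|\Phi|^2$.

The norm $|UX^0U^T|$ does not depend on $U$. Bayes' formula therefore shows that the conditional law of $U$ given $(X^0,Z)$ is the measure $\nu$ of Lemma \ref{l:group}, with $A_j=X_j^0$ and $B_j=Z_j/s$. On the event $\Omega=\{\max_j\|Z_j\|\le R+3\sqrt s\}$ that lemma applies, and
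\[
|\Psi|^2\le\|\Psi\|\,\Tr\Psi\le\frac{16n}\kappa\,(\tr\Phi(X^0))^2 .
\]
Off $\Omega$ we use $|\Psi|\le|\Phi(X^0)|$. The complement of $\Omega$ is contained in the event $\{\max_j\|G_j\|>3\}$, which is independent of $X^0$ and has probability at most $de^{-n/2}$ (see \cite[Theorem II.13]{DS}). Thus
\[
\E|\Psi|^2\le\frac{16n}\kappa\,\E(\tr\Phi)^2+de^{-n/2}\,\E|\Phi|^2 .
\]
Dividing by $\E|\Phi|^2=n\,\E\,\tr\Phi^2$ gives (\ref{rev}).
\end{proof}

Inequality (\ref{rev}) is a reverse H\"older inequality: a matrix function that is not too sensitive to $X$ cannot be carried by a few eigenvectors. We now apply it to powers of the resolvent.

\begin{proposition}\label{p:gap}
Let $P$ be a self-adjoint polynomial and $H=P(X)$. There is $C_1=C_1(P,d,R,\kappa)$ such that the following holds for $\eps\in(0,1)$, $D>0$ and $n\ge n_0(\eps,D,P,d,R,K,\kappa)$. If $\lambda\in\mathbb R$ satisfies
\begin{equation}\label{small}
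\overline N_H([\lambda-\eps,\lambda+\eps])\le e^{-C_1/\eps^2},
\end{equation}
then with probability at least $1-n^{-D}$ no eigenvalue of $H$ lies within $n^{-1/5}$ of $\lambda$.
\end{proposition}

\begin{proof}
On $\mathcal B_R$ the differential of $P$ has norm at most some $L=L(P,R)$. For $n^{-1/5}\le\eta\le1$ and $p\ge2$ put
\[
r(x)=|x-\lambda-i\eta|^{-1},\qquad t_p=\tr r(H)^p,\qquad m_p(\eta)=\E t_p .
\]

\emph{Step 1: concentration.} The quantity $t_p^{1/p}$ is the normalized Schatten norm of $(H-\lambda-i\eta)^{-1}$. By the resolvent identity, it is an $L\eta^{-2}$-Lipschitz function on $\mathcal B_R$. Theorem \ref{t:KLS} and Lemma \ref{l:poi}(ii) give
\begin{equation}\label{conc}
\PP\{t_p^{1/p}>m_p^{1/p}+1\}\le Ce^{-c\eta^2\sqrt n}\le Ce^{-cn^{1/10}} .
\end{equation}
Let $B=4/\eps^2$, and suppose that $m_2(\eta)\le B$. Since $t_p\le n^{p/5}$, (\ref{conc}) implies, for fixed $p$ and large $n$,
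\begin{equation}\label{fact}
\E\{t_2t_{2p}\}\le4Bm_{2p}+1,\qquad \E t_p^2\le(m_p^{1/p}+1)^{2p}+1 .
\end{equation}

\emph{Step 2: doubling the exponent.} Let $f=r^p$ and $\Phi=f(H)$. From $|r[x,y]|\le r(x)r(y)$ we get
\[
f[x,y]^2\le p^2\big(r(x)^{2p}r(y)^2+r(x)^2r(y)^{2p}\big).
\]
Lemma \ref{l:der} then gives $n^{-2}\E|\nabla\Phi|^2\le2p^2L^2\,\E\{t_2t_{2p}\}$. If $m_{2p}\ge1$, this is at most $10p^2L^2Bm_{2p}$ by (\ref{fact}). The left side of (\ref{rev}) is then at least $e^{-10sp^2L^2B}$, which exceeds $2de^{-n/2}$ for large $n$. We conclude that
\begin{equation}\label{dbl}
m_2\le B\quad\Longrightarrow\quad m_{2p}\le\frac{32}\kappa\,e^{10sp^2L^2B}\big((m_p^{1/p}+1)^{2p}+1\big).
\end{equation}
This is trivially true also when $m_{2p}<1$. For $p=2$ it reads
\begin{equation}\label{m4}
m_2\le B\quad\Longrightarrow\quad m_4\le e^{C_2B},
\end{equation}
with $C_2=C_2(P,d,R,\kappa)>0$.

\emph{Step 3: approaching the real axis.} Put $C_1=4C_2$ and $\eta_0^2=e^{-C_2B}=e^{-C_1/\eps^2}$. By (\ref{small}),
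\[
m_2(\eta_0)\le\eps^{-2}+1\le B-2 .
\]
Also $m_2'(\eta)=-2\eta\,m_4(\eta)$. So if $m_2\le B$ on an interval $[\eta,\eta_0]$ with $\eta\ge n^{-1/5}$, then (\ref{m4}) gives
\[
m_2(\eta)\le m_2(\eta_0)+\eta_0^2e^{C_2B}\le B-1 .
\]
By continuity, $m_2\le B$ on all of $[n^{-1/5},\eta_0]$.

Now fix $\eta=n^{-1/5}$. Iterating (\ref{dbl}) shows that, for each $p=2^k$, $m_p$ is bounded uniformly in $\lambda$ and in large $n$. An eigenvalue within $\eta$ of $\lambda$ forces $t_p\ge n^{-1}(2\eta)^{-p}$. The probability of this is at most $2^pn^{1-p/5}m_p$, and it remains to take $p$ large.
\end{proof}

We turn to the theorems, starting with the one that needs no symmetry.

\begin{theorem}\label{t:norm}
Let $Y$ be a centered log-concave $n\times m$ matrix with $\Cov Y\le K^2/n$, and let $M_{n,m}$ be given by (\ref{Hnm}). Then, with a universal constant $C$,
\begin{align}
\E\|Y\|&\le CK\big(1+\sqrt{m/n}\big),\label{n1}\\
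\E\|M_{n,m}-\E M_{n,m}\|&\le CK^2\big(1+\sqrt{m/n}\big)\max_\alpha|\tau_\alpha| .\label{n2}
\end{align}
\end{theorem}

\begin{proof}
By Theorem \ref{t:KLS}, $\Lambda(Y)\le CK^2/n$. Proposition \ref{p:norm}, applied to the symmetric matrix of size $n+m$ with off-diagonal blocks $Y$ and $Y^T$, gives (\ref{n1}).

For (\ref{n2}), let $T=\mathrm{diag}(\tau_\alpha)$ with $\|T\|\le1$, and let $R$ be the right side of (\ref{n1}). Let $\pi$ be the nearest point projection onto $\{\|Y\|\le R\}$. It is $1$-Lipschitz and truncates the singular values at $R$. The matrix $M'=\pi(Y)T\pi(Y)^T$ is a $2R$-Lipschitz function of $Y$. So Proposition \ref{p:norm} gives $\E\|M'-\E M'\|\le CRK$.

With $\zeta=(\|Y\|-R)_+$ we have
\[
\|M_{n,m}-M'\|\le2(R+\zeta)\zeta,\qquad \E\zeta^2\le\Var\|Y\|\le CK^2/n .
\]
Hence $\E\|M_{n,m}-M'\|\le CRK$, and (\ref{n2}) follows.
\end{proof}

Taking $\tau_\alpha=n/m$ in (\ref{n2}) gives (\ref{cov}). We can now prove the main result.

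\begin{theorem}\label{t:main}
Fix $d,K,\kappa$. For each $n$, let $X=X^{(n)}$ be a $(K,\kappa)$-family of $d$ matrices of size $n$. Let $P$ be a self-adjoint polynomial and $H=P(X)$.
\begin{itemize}
\item[(i)] There is $C=C(P,d,K,\kappa)$ such that for all $\eps\in(0,1)$, $D>0$ and sufficiently large $n$, the following holds with probability at least $1-n^{-D}$. For every eigenvalue $\lambda$ of $H$, both $N_H$ and $\overline N_H$ give mass at least $e^{-C/\eps^2}$ to $[\lambda-\eps,\lambda+\eps]$.
\item[(ii)] If $\overline N_H$ converges weakly to $N$, then almost surely the spectrum of $H$ converges to $\mathrm{supp}\,N$ in the Hausdorff distance.
\item[(iii)] If $\phi(Q)=\lim_n\E\,\tr Q(X)$ exists for every polynomial $Q$, then $X$ converges strongly: for every $Q$, almost surely,
\[
\lim_{n\to\infty}\tr Q(X)=\phi(Q),\qquad \lim_{n\to\infty}\|Q(X)\|=\lim_{k\to\infty}\phi\big((Q^*Q)^k\big)^{1/2k}.
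\]
\end{itemize}
\end{theorem}

\begin{proof}
By (\ref{n1}), Theorem \ref{t:KLS} and Lemma \ref{l:poi}(ii), there is $R=CK$ such that
\begin{equation}\label{tail}
\PP\{\|X_j\|>R+tK\}\le Ce^{-c(1+t)\sqrt n},\qquad t\ge0 .
\end{equation}
Condition $X$ on the convex invariant set $\mathcal B_R$. This preserves log-concavity and invariance, and for large $n$ it at most doubles the covariance bound. It changes probabilities by $O(e^{-c\sqrt n})$ and each mixed moment by $o(1)$. After enlarging $K$, we may thus assume that $X\in\mathcal B_R$. The spectrum of $H$ then lies in a fixed bounded interval. Moreover, for a Lipschitz function $f$, the function $\tr f(H)$ of $X$ is $O(n^{-1/2})$-Lipschitz, so
\begin{equation}\label{sa}
\PP\{|\tr f(H)-\E\,\tr f(H)|>n^{-1/2}\,\mathrm{Lip}(f)\}\le Ce^{-c\sqrt n}.
\end{equation}

(i) Suppose first that all $n_i$ are even. Apply Proposition \ref{p:gap} at the $O(n^{1/5})$ points of a grid of mesh $n^{-1/5}$ in the above interval. With the required probability, each eigenvalue $\lambda$ lies within $n^{-1/5}$ of a grid point $\lambda'$ at which (\ref{small}) fails. For each grid point $\lambda'$, apply also (\ref{sa}) to the piecewise linear function equal to $1$ on $[\lambda'-\eps,\lambda'+\eps]$ and to $0$ outside $[\lambda'-2\eps,\lambda'+2\eps]$. It follows that both measures give mass at least $\frac12e^{-C_1/\eps^2}$ to $[\lambda-3\eps,\lambda+3\eps]$. This is (i), after renaming $\eps$.

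In general, delete one coordinate from each block of odd size. Let $\Pi$ be the projection onto the remaining coordinates, and let $X'=\Pi X\Pi$, acting on the range of $\Pi$. For large $n$ this is a $(K,\kappa/2)$-family with even blocks, so (i) holds for $H'=P(X')$. The matrices $H$ and $H'\oplus0$ differ by a matrix of bounded rank. Hence $N_H$ and $N_{H'}$ differ by $O(1/n)$ on every interval. It suffices to show that, with overwhelming probability, each eigenvalue of $H$ is within $O(n^{-1/4})$ of an eigenvalue of $H'$.

Write $X=UX^0U^T$, where $U$ is Haar distributed on $O(n_1)\times\dots\times O(n_q)$ and $X^0$ is an independent copy of $X$. If $(u_a^0)$ is an orthonormal eigenbasis of $P(X^0)$, then $u_a=Uu_a^0$ is one for $H$. For every monomial $w$ we have $w(X)u_a=Uw(X^0)u_a^0$. By the Gaussian tail bound for a coordinate on the sphere, outside an event of probability $O(ne^{-c\sqrt n})$,
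\[
|(I-\Pi)w(X)u_a|\le Cn^{-1/4}
\]
for all $a$ and all $w$ of degree at most $\deg P$, including $w=1$. Induction on the degree now gives $w(X')\Pi u_a=\Pi w(X)u_a+O(n^{-1/4})$. Thus $|(H'-\lambda_a)\Pi u_a|=O(n^{-1/4})$, while $|\Pi u_a|=1-o(1)$. This proves (i).

(ii) The mass that $\overline N_H$ gives to $\{x:\mathrm{dist}(x,\mathrm{supp}\,N)\ge\eps\}$ tends to zero. By (i) and the Borel--Cantelli lemma, almost surely all eigenvalues eventually lie within $2\eps$ of $\mathrm{supp}\,N$. Conversely, (\ref{sa}) shows that $N_H\to N$ weakly almost surely. So every neighborhood of a point of $\mathrm{supp}\,N$ eventually contains an eigenvalue. Compactness of $\mathrm{supp}\,N$ gives (ii).

(iii) The convergence of traces follows from (\ref{sa}), applied to the real and imaginary parts of $Q$. For $P=Q^*Q$, the measures $\overline N_H$ converge to the compactly supported measure with moments $\phi(P^k)$. The right endpoint of its support is $\lim_k\phi(P^k)^{1/k}$, and (ii) applies.
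\end{proof}

For the models (\ref{V}), the hypothesis of (iii) can be checked by approximating the Langevin dynamics, in the spirit of \cite{GS,Jek}.

\begin{theorem}\label{t:V}
Let $V$ be a self-adjoint polynomial and $\gamma>0$. Assume that $\Tr V(X)-\gamma|X|^2/2$ is a convex function of $d$ hermitian $n\times n$ matrices, for every $n$. Then the family $X$ with density proportional to (\ref{V}) converges strongly, i.e., the hypothesis and the conclusion of Theorem \ref{t:main}(iii) hold.
\end{theorem}

\begin{proof}
The gradient of $\Tr V$ is a $d$-tuple $DV$ of self-adjoint polynomials, independent of $n$. Integration by parts gives $\E(X,DV(X))=dn$. Convexity gives $(X,DV(X))\ge\gamma|X|^2-C\sqrt n\,|X|$. Hence $\E|X|^2\le Cn$. By unitary invariance the $\E X_j$ are scalar matrices, and they are therefore bounded. Lemma \ref{l:poi}(iii) gives $\Cov X\le1/\gamma n$. So the real and imaginary parts of the $X_j$ form a $(K,1)$-family. It remains to prove that the moments converge.

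By (\ref{tail}), each moment of $\|X_j\|$ is bounded in $n$, and for some $R$ we have $X\in\mathcal B_R$ outside an event of probability $O(e^{-c\sqrt n})$. Here $\mathcal B_R$ is taken in the space of hermitian families. Write $|A|_2=(n^{-1}\E|A|^2)^{1/2}$. Let $X(t)$ be the stationary solution of
\[
dX=-DV(X)\,dt+\sqrt{2/n}\,d\beta,
\]
where $\beta$ is a standard Brownian motion in that space. For small $h>0$ put $F(X)=X-hDV(X)$, and let $\xi_k$ be the increment of $\sqrt{2/n}\,\beta$ on $[kh,(k+1)h]$. The moment bounds give $\|n^{-1/2}|X(t)-X(t')|\|_{L^4}\le C\sqrt h$ for $|t-t'|\le h$. Since $DV$ is polynomial, the Schwarz inequality then yields
\[
|X((k+1)h)-F(X(kh))-\xi_k|_2\le Ch^{3/2}.
\]

Let $\pi$ be the nearest point projection onto $\mathcal B_R$. It is $1$-Lipschitz and truncates the eigenvalues of each matrix. On $\mathcal B_R$ the Hessian of $\Tr V$ lies between $\gamma$ and a constant, so for small $h$ the map $F$ is $(1-\gamma h)$-Lipschitz there. Define $W_0=0$ and $W_{k+1}=\pi(F(W_k)+\xi_k)$. The errors $e_k=|W_k-\pi X(kh)|_2$ satisfy
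\[
e_{k+1}\le(1-\gamma h)e_k+Ch^{3/2}+o(1),\qquad n\to\infty .
\]
Hence $\limsup_ne_k\le C(1-\gamma h)^k+C\sqrt h$, which can be made arbitrarily small.

For fixed $h$ and $k$, the bounded family $W_k$ is obtained from independent GUE matrices by finitely many polynomial operations and applications of a continuous function. Its moments converge, by Voiculescu's theorem \cite{Voi} and polynomial approximation. On $\mathcal B_R$ we have $|\tr Q(A)-\tr Q(A')|\le C_Qn^{-1/2}|A-A'|$. Therefore $\E\,\tr Q(X)$ is a Cauchy sequence in $n$.
\end{proof}

\begin{remark}
Theorem \ref{t:main} applies to the matrix (\ref{Hnm}) with dependent columns. Let $m/n\to c>0$. Let $Y$ be log-concave with $\E|Y|^2=m$, and assume that $UYU'$ has the same law as $Y$ for all $U\in O(n)$ and $U'\in O(m)$. Then $\E Y=0$ and $\Cov Y\le1/n$. Assume also that the counting measures of $H_n^{(0)}$ and of $T=\mathrm{diag}(\tau_\alpha)$ converge to compactly supported limits, and that their spectra converge to the supports of these limits.

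For $\eps>0$ and large $n$, the eigenvalues of $H_n^{(0)}$ and $T$ can be moved by at most $\eps$ so that each value is taken at least $\kappa(\eps)n$ times. By (\ref{n1}) and concentration, this moves the eigenvalues of $H_{n,m}$ by $O(\eps)$ with overwhelming probability. For the modified data, the matrices
\[
X_1=\begin{pmatrix}0&Y\\0&0\end{pmatrix},\qquad X_2=H_n^{(0)}\oplus T,\qquad X_3=I_n\oplus0
\]
satisfy Definition \ref{d:fam}, the blocks being the eigenspaces of $H_n^{(0)}$ and of $T$. Moreover,
\[
X_3X_2X_3+X_1X_2X_1^T+b(I-X_3)=H_{n,m}\oplus bI_m .
\]
Take the constant $b$ large, apply Theorem \ref{t:main}(i) and (\ref{sa}), and let $\eps\to0$. We find that whenever $\overline N_{H_{n,m}}$ converges weakly, the spectrum of $H_{n,m}$ converges almost surely to the support of the limit.
\end{remark}

\end{document}
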